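\documentclass[10pt]{amsart}
\usepackage{geometry,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\C}{\mathcal{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-uniqueness for stochastic Hamilton--Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Lions--Souganidis well-posedness theory does not extend to Hamiltonians depending on both the unknown and its gradient. For one explicit smooth Hamiltonian, and every continuous signal of infinite variation near time zero (e.g.\ a Brownian path), some bounded uniformly continuous datum has uncountably many solutions. In the plane we find the critical regularity of the datum, which for Brownian motion is the modulus $r\sqrt{\log(1/r)}$. In contrast, for Lipschitz data we prove well-posedness for general smooth Hamiltonians and arbitrary geometric rough signals, up to a blow-up time which can be finite.
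\end{abstract}

\maketitle

\section{Introduction}

We are interested in Hamilton--Jacobi equations driven by an irregular signal $\xi:[0,1]\to\R^m$,
\begin{equation}\label{eq:HJ}
du=\sum_{i=1}^m H^i(Du,u,x)\,d\xi^i\quad\text{in }\R^d,\qquad u(0,\cdot)=u_0\in BUC(\R^d).
\end{equation}
We call $H$ \emph{admissible} if it is smooth, $H(0,0,\cdot)$ and $\partial_uH$ are bounded, and each derivative of order at least one is bounded on $\{|u|\le M\}$ for every $M$. When $\xi$ is smooth, \eqref{eq:HJ} then has a unique viscosity solution $S(u_0,\xi)$.
\smallskip

By a signal we mean a continuous path if $m=1$, and a geometric $q$-rough path, for some $q\geq1$, if $m\ge2$. Signals converge in the uniform and rough path metrics respectively. A \emph{solution} on $[0,T]$ is a uniform limit of $S(u_0^n,\xi^n)$, where $u_0^n\to u_0$ uniformly and $\xi^n\to\xi$ with $\xi^n$ smooth. The problem is \emph{well posed} on $[0,T]$ if all such sequences converge, in which case the solution is unique. Any notion of solution which extends the classical one and is stable under these limits must accept all solutions in this sense.
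\smallskip

The pathwise theory of \eqref{eq:HJ} is due to Lions and Souganidis, see the survey \cite{Sou19}. They proved well-posedness when $H=H(Du)$ \cite{LS98a,LS98b} and when $H=H(u)$ \cite{LS00}. Hamiltonians linear in $Du$ can be removed by a flow transformation \cite{CFO11}. For nonlinear $H(Du,x)$ and one signal there are results under further conditions on $H$ or $\xi$ \cite{FGLS17,Sou19}, and a treatment of several Brownian signals is announced in \cite{Sou19}. Seeger \cite{See18} obtained existence for such equations, given a comparison principle.
\smallskip

The case where $H$ depends on $u$ and is nonlinear in $Du$ is part of the general equation posed in \cite{Sou19}, but is left open there. The closest work we know of is that of Buckdahn, Keller, Ma and Zhang \cite{BKMZ20}. They construct local classical solutions for such Hamiltonians and develop a viscosity theory, whose full comparison theorem concerns semilinear noise. To our knowledge the following statement has remained undecided, even for a single Brownian motion:
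\begin{align*}
\textbf{Assertion (W)}_{d,\xi}\quad&\text{For every admissible $H$ and every $u_0\in BUC(\R^d)$,}\\
&\text{problem \eqref{eq:HJ} is well posed on $[0,T]$ for some $T>0$.}
\end{align*}

\begin{theorem}\label{thm:intro}
Let $d\ge1$. Assertion {\rm\textbf{(W)}}$_{d,\xi}$ is false for every scalar signal which has infinite variation on each interval $[0,t]$. It becomes true, for every $m$ and every signal, if $u_0$ is required to be Lipschitz.
\end{theorem}

The counterexample rests on the idea by which Gassiat \cite{Gas21} disproved uniqueness for reflected rough differential equations. In his linear equation, a one-sided constraint retains the gain made when the signal rises and cancels the loss when it falls. Infinitely many gains, accumulating at time $0$, let a solution leave the point where the noise vanishes. Our equation is linear in $u$ and has no boundary. The constraint is supplied by the comparison principle: a solution lying above two affine functions also lies above their average, and this average can gain height while the original two stand still. Repeated convexification has been used before, for $H=H(Du)$, to show that $H$ must be a difference of convex functions if all continuous signals are to be allowed \cite{LS98b}.
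\smallskip

Section 2 contains the example and the precise statements. The results on the examples are proved in Section 3. The general theory for Lipschitz data, which does not depend on Section 3, is postponed to Section 4.

\section{Main results}

Our example is
\begin{equation}\label{eq:ex}
du=u\,h(Du)\,d\xi,\qquad h(p)=\big(\cos p_1\cos p_2\,(\cos p_1-\cos p_2)\big)^2,
\end{equation}
with $d\in\{1,2\}$, where $p_2=0$ if $d=1$. Adding dummy variables gives examples in all dimensions. The multiple solutions below take values in $[0,1]$, so the Hamiltonian may be replaced by one which is bounded with all its derivatives.

Say that $u_0$ \emph{branches} if there is a solution $\bar u$ on $[0,1]$ with $\bar u(t,0)>0$ for all $t>0$, another with $u(\cdot,0)\equiv0$, and, for each $a\in[0,\bar u(1,0)]$, one with $u(1,0)=a$.

\begin{theorem}\label{thm:var}
(1) If $\xi$ has finite variation, then \eqref{eq:ex} is well posed on $[0,1]$ for all $u_0\in BUC$.

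(2) If $\xi$ has infinite variation on each interval $[0,t]$, then some $u_0\in BUC$ branches. If $\xi$ is random and has this property almost surely, then some deterministic $u_0$ branches almost surely.
\end{theorem}

The datum is a well with a cusp at its bottom, where it vanishes. If the walls have slope of order $n$, each rise of $\xi$ by $n^{-2}$ multiplies a lower bound for the height of the bottom by $e^{1/n^2}$. Near a cusp $n$ is arbitrarily large, so the equation detects arbitrarily small oscillations of $\xi$.

We next determine how sharp the cusp has to be. For $\beta>0$, let $\C_\beta$ consist of the bounded functions with modulus of continuity $O(r\log(1/r)^\beta)$ as $r\to0$. Call $\xi$ \emph{$\alpha$-irregular} if, for some $c>0$, its oscillation on every interval $I\subset[0,1]$ is at least $c|I|^\alpha$. This is a form of the H\"older roughness of \cite{HP13}.

\begin{theorem}\label{thm:sharp}
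Let $d=2$, $\alpha\in(0,1)$ and $\beta_\alpha=\frac{\alpha}{2(1-\alpha)}$.

(1) If $\beta<\beta_\alpha$, then \eqref{eq:ex} is well posed on $[0,1]$ for all $u_0\in\C_\beta$ and all $\alpha$-H\"older $\xi$.

(2) If $\beta>\beta_\alpha$, there is $u_0\in\C_\beta$ which branches for every $\alpha$-irregular $\xi$. Moreover $u_0$ is itself a stationary solution, and $\bar u(t)$ is a measurable function of $\xi|_{[0,t]}$.
\end{theorem}

\begin{remark}
Fractional Brownian motion of index $\gamma\in(0,1)$ is a.s.\ $\alpha$-H\"older for $\alpha<\gamma$. It is a.s.\ $\alpha$-irregular for $\alpha>\gamma$, by the bound $\mathbb P(\sup_{[0,1]}|\xi|\le\varepsilon)\le \exp(-c\varepsilon^{-1/\gamma})$ for small $\varepsilon$ \cite{MR95}, scaling, and Borel--Cantelli on dyadic intervals. So the critical exponent is $\beta_\gamma$, which is $1/2$ for Brownian motion. Above it we obtain two adapted solutions, from a datum which is H\"older of every order less than one.
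\end{remark}

For Lipschitz data we return to the general equation.

\begin{theorem}\label{thm:lip}
Let $d,m\ge1$, let $H$ be admissible and let $\xi$ be any signal.

(1) Let $u_0\in W^{1,\infty}$. Either \eqref{eq:HJ} is well posed on $[0,1]$, with a solution bounded in $W^{1,\infty}$, or there is $T^*\in(0,1]$ such that this holds on $[0,T]$ for all $T<T^*$ and $\|u(t)\|_{W^{1,\infty}}\to\infty$ as $t\uparrow T^*$.

(2) Suppose that $H$ does not depend on $u$, and that $\xi$ is a geometric $q$-rough path whose homogeneous norm satisfies
\begin{equation}\label{eq:levy}
\|\xi\|_{q\text{-var};[s,t]}\le C\sqrt{(t-s)\log(2/(t-s))},\qquad 0\le s<t\le 1.
\end{equation}
Then there is no blow-up in (1), and \eqref{eq:HJ} is well posed on $[0,1]$ for all $u_0\in BUC$.
\end{theorem}

The Brownian rough path satisfies \eqref{eq:levy} for $q>2$, by scaling and Gaussian tails. Part (2) thus overlaps with the result announced in \cite{Sou19}. We include it for comparison with our last theorem, which shows that blow-up can occur if $H$ depends on $u$ or if $\xi$ is rougher.

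\begin{theorem}\label{thm:blow}
Let $d=2$, $m=1$, $g(p)=\sin(p_1+\pi\sin p_2)$, and let $\sigma\in C_c^\infty(\R^2,\R^2)$ satisfy $\sigma(x)=x$ near $0$. Let $\xi$ be $\alpha$-irregular, and assume either
\[
\text{(a)}\ \ H=u\,g(p),\ \ \alpha<1,\qquad\text{or}\qquad
\text{(b)}\ \ H=\frac{g(p)\,p\cdot\sigma(x)}{\sqrt{1+|p|^2}},\ \ \alpha<\frac12 .
\]
Given $T\in(0,1]$, the solution with $u_0=\min(R_0|x|,1)$ blows up by time $T$ if $R_0$ is large enough.
\end{theorem}

\begin{remark}
Theorem \ref{thm:intro} follows from Theorems \ref{thm:var} and \ref{thm:lip}. We do not decide the case $\beta=\beta_\alpha$, nor whether the solutions of Theorem \ref{thm:blow} can be continued in $BUC$. Our positive results allow a first order drift (take $\xi^1_t=t$), but not second order terms.
\end{remark}

\section{Proofs for the examples}

\subsection{Preliminaries}

\subsubsection{Notation and standard facts}
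We write $|x|_1=\sum|x_i|$ and $\cR=\{\frac\pi2,\frac{3\pi}2,\dots\}$. For smooth signals we freely use the classical theory of viscosity solutions \cite{CIL92}. This includes comparison, in the whole space or in a domain on whose boundary the inequality is known, and finite speed of propagation.

If $m=1$, characteristics give a classical solution from any datum $\varphi\in C_b^\infty$ at time $s$. It is a function of $(\xi_t-\xi_s,x)$, and exists while $|\xi_t-\xi_s|$ stays below a constant depending on $H$ and $\|\varphi\|_{C^2}$.

\subsubsection{Affine solutions}
Note that $0\le h\le4$, that $h$ has the symmetries of the square, and that $h(p)=0$ if $|p_1|=|p_2|$ or if some $|p_i|\in\cR$. In particular constants solve \eqref{eq:ex}. After an increment $\delta$ of the signal, an affine function $c+p\cdot x$ is multiplied by $\lambda_\delta(p)$, where
\[
\partial_\delta\lambda=\lambda\,h(\lambda p),\qquad\lambda_0=1 .
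\]
Thus $|\log\lambda_\delta|\le4|\delta|$. Differentiating twice in $p$ and using Gronwall's lemma,
\begin{equation}\label{eq:lambda}
\|\lambda_\delta-1\|_{C^2(\{|p|\le2R\})}\le C|\delta|\qquad\text{if }R\ge1,\ |\delta|R\le1 .
\end{equation}
A family $w(p)+p\cdot x$, indexed by a compact set $Q$, becomes $w_\delta(P)+P\cdot x$, where
\begin{equation}\label{eq:wdelta}
w_\delta(P)=w(\mu P)/\mu,\qquad\mu=\lambda_{-\delta}(P),\qquad P\in Q_\delta=\{\lambda_\delta(p)p:p\in Q\}.
\end{equation}
As long as $Q_\delta$ is convex and $w_\delta$ is strictly concave, the maximum of this family is attained at a unique index. It is therefore $C^1$ in $(\delta,x)$ and gives a classical solution. The same holds for the minimum if $w_\delta$ is strictly convex.

\begin{lemma}\label{lem:stab}
There are $c,C>0$ with the following property. Let $R\in\cR$, let $\xi$ be smooth, and suppose that $[0,1]$ is split into $N$ intervals on which $\xi$ oscillates by at most $cR^{-2}$. If $\eta>0$ and two solutions of \eqref{eq:ex} satisfy $u(0,x)-v(0,y)\le\eta+R|x-y|_1$ for all $x,y$, then
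\[
u(t,x)-v(t,y)\le3\eta\, e^{CN/R^2}+R|x-y|_1 .
\]
\end{lemma}

\begin{proof}
Take $Q=[-R,R]^d$ and $w(p)=3-|p|^2/R^2\in[1,3]$. Since $h=0$ on $\partial Q$, we have $Q_\delta=Q$. By \eqref{eq:lambda}, $w_\delta=3/\mu-\mu|P|^2/R^2$ equals $w+O(\delta)$ in $C^2(Q)$. So for $|\delta|\le cR^{-2}$ it is strictly concave and at most $(1+CR^{-2})w$. Set
\[
\Phi_\eta(\delta,z)=\max_{P\in Q}\big(\eta w_\delta(P)+P\cdot z\big).
\]
On an interval of the partition starting at $s$, the function $\Phi=\Phi_\eta(\xi_t-\xi_s,z)$ is a classical solution. Since $u(t,x)$ and $v(t,y)$ are tested with the same gradient $D\Phi(t,x-y)$, doubling the variables shows that $M(t)=\sup_{x,y}(u(t,x)-v(t,y)-\Phi(t,x-y))_+$ satisfies $M'\le4|\dot\xi|M$ in the viscosity sense. Hence $M(s)=0$ implies $M=0$ on the interval.

It remains to iterate, using $\Phi_\eta(\delta,\cdot)\le\Phi_{(1+CR^{-2})\eta}(0,\cdot)$ and $\eta\le\Phi_\eta(0,z)-R|z|_1\le3\eta$.
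\end{proof}

Taking $u=v$ and $\eta\to0$ shows that Lipschitz constants in $\cR$ are preserved. By Theorem \ref{thm:lip}(1), \emph{equation \eqref{eq:ex} is well posed on $[0,1]$ for all data in $W^{1,\infty}$ and all signals}.

\subsubsection{The initial data}
Let $\omega\le1$ be a concave modulus of continuity. Define
\begin{equation}\label{eq:datum}
\eta_R=\sup_{r\ge0}(\omega(r)-Rr),\qquad\psi(r)=1\wedge\inf_{R\in\cR}(\eta_R+Rr),\qquad u_0(x)=\psi(|x|_1).
\end{equation}
Then $\eta_R\downarrow0$ as $R\to\infty$, and $\omega(r)\le\psi(r)\le\omega(r)+\pi r$. For the upper bound, take a supergradient $\rho$ of $\omega$ at $r$ and $R\in\cR\cap[\rho,\rho+\pi]$.

For $R\in\cR$, the cones $c+R|x|_1$ are stationary solutions away from the origin. Since $u_0(0)=0$, it follows that $u_0$ is a stationary supersolution everywhere. Thus
\begin{equation}\label{eq:zero}
S(u_0,\xi)(t,0)=0\quad\text{for every smooth }\xi .
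\end{equation}
If $d=2$, $u_0$ is also the maximum of the four functions $\psi((\pm x_1\pm x_2)_+)$. These are stationary solutions, because $h$ vanishes on the diagonals. Therefore
\begin{equation}\label{eq:stat}
S(u_0,\xi)\equiv u_0\quad\text{for every smooth $\xi$, if }d=2 .
\end{equation}

\begin{lemma}\label{lem:comp}
Let $\xi^n\to\xi$ with $\xi^n$ smooth. The functions $S(u_0\vee\varepsilon,\xi^n)$, $n\ge1$, $\varepsilon\in[0,1]$, attain their spatial minimum at $x=0$ and form a precompact set for uniform convergence.
\end{lemma}

\begin{proof}
Let $u$ be one of them. By continuity in $\varepsilon$ we may assume $\varepsilon>0$, so that $u$ is Lipschitz in $x$.

Let $\nu$ be a unit normal to a symmetry axis of the square ($\nu=\pm1$ if $d=1$), and let $J$ be the reflection across $\{x\cdot\nu=a\}$, $a>0$. Then $u(t,Jx)$ is a solution, and $|Jx|_1\le|x|_1$ on $\{x\cdot\nu\ge a\}$. Comparison on this half-space gives $u(t,Jx)\le u(t,x)$ there. So $u$ is nondecreasing in the direction $\nu$ on $\{x\cdot\nu>0\}$. Consequently its minimum is at $0$, and almost everywhere the angle between $Du$ and $x$ is at most $\pi/4$.

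For $\theta\ge1$, the solution $\theta^{-1}u(t,\theta x)$ starts below $u$, by concavity of $\psi$. Hence $x\cdot Du\le u\le1$, and $|Du|\le\sqrt2/|x|$.

Since constants are solutions, $u(t,0)$ is nondecreasing. Comparison with a cone on $[0,t]\times(\R^d\setminus\{0\})$ then gives
\[
0\le u(t,x)-u(t,0)\le\eta_R+R|x|_1,\qquad R\in\cR .
\]
These bounds yield a common modulus of continuity in $x$. A common modulus in $t$ follows by enclosing $u(s,\cdot)$ between two nearby smooth functions and comparing with the classical solutions issued from them.

Finally $1\ge u\ge S(1\wedge|x|_1,\xi^n)$. The right-hand sides converge uniformly, and each equals $1$ outside a compact set. So $u\to1$ as $|x|\to\infty$, uniformly over the family, and Arzel\`a--Ascoli applies.
\end{proof}

\subsection{Proof of Theorems \ref{thm:var} and \ref{thm:sharp}}

\begin{proof}[Proof of part (1) of both theorems]
Let $v^R$ be the inf-convolution of $u_0$ with $R|\cdot|_1$, $R\in\cR$, and put $e_R=\|u_0-v^R\|_\infty$. Split $[0,1]$ into $N_R$ intervals on which $\xi$ oscillates by at most $cR^{-2}/2$. For any approximations $(u_0^n,\xi^n)$, Lemma \ref{lem:stab} gives
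\[
\limsup_n\|S(u_0^n,\xi^n)-S(v^R,\xi^n)\|_\infty\le3e_R\exp(CN_R/R^2).
\]
Since $S(v^R,\xi^n)$ converges, it suffices that the right-hand side tend to $0$ as $R\to\infty$. If $\xi$ has finite variation, we can take $N_R=O(R^2)$, while $e_R\to0$. If $\xi$ is $\alpha$-H\"older and $u_0\in\C_\beta$, then $N_R=O(R^{2/\alpha})$ and $e_R\le\exp(-c'R^{1/\beta})$ for large $R$. This suffices because $\beta<\beta_\alpha$ means $1/\beta>2/\alpha-2$.
\end{proof}

We turn to non-uniqueness. Call an interval \emph{$n$-active} if it contains $2n^2$ non-overlapping intervals over each of which the increment of $\xi$ is greater than $n^{-2}$. This property survives small uniform perturbations of $\xi$. Below, $n_*$ is a large absolute constant.

\begin{lemma}\label{lem:lift}
Let $\xi$ be smooth, let $[s,t]$ be $n$-active with $n\ge n_*$, and let $D=\{|x|_1\le\ell/n\}$ with $\ell>0$. If a solution of \eqref{eq:ex} satisfies $u\ge17n|x|_1$ on $[s,t]\times D$ and $u(s,\cdot)\ge\ell$, then $u(t,0)\ge2\ell$.
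\end{lemma}

\begin{proof}
On $\partial D$, every function $c+px_1$ with $c\le4\ell$ and $|p|\le4\pi n$ is below $17\ell\le u$. So we may compare $u$ on $D$ with affine solutions staying in this range. For $0<a\le4\ell$ consider the property
\[
(P_a)\qquad u\ge a\cos\frac{\pi j}{2n}+2\pi j\,x_1\quad\text{on $D$, for all integers }|j|\le n .
\]
These affine functions are stationary, so once $(P_a)$ holds it holds up to time $t$. At time $s$ we have $u\ge\max(\ell,2\pi n|x_1|)\ge\ell(1-|j|/n)+2\pi jx_1$ on $D$, which gives $(P_{\ell/2})$.

Put $\delta=n^{-2}$. Each of the $2n^2$ rises contains an interval $[s',t']$ with $\xi_{t'}-\xi_{s'}=\delta$, on which $\xi_{s'}\le\xi\le\xi_{t'}$. Suppose that $(P_a)$ holds at $s'$, with $a\le2\ell$. Averaging consecutive inequalities, we get for each half-integer $i$ with $|i|<n$
\[
u(s',x)\ge c_i+2\pi i\,x_1,\qquad c_i=a\cos\frac{\pi}{4n}\cos\frac{\pi i}{2n}.
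\]
Now $h(2\pi i,0)=4$, and the slope of the corresponding affine solution moves by $O(1/n)$ during $[s',t']$. Hence $h\ge2$ along it, and the function is multiplied by some $\lambda\in[e^{2\delta},2]$, the same for $i$ and $-i$. Using both signs,
\[
u(t',x)\ge\lambda\big(c_i+2\pi|i\,x_1|\big)\ge e^{2\delta}c_i+2\pi i\,x_1 .
\]
Average consecutive inequalities once more. Since $\cos^2\frac\pi{4n}\ge e^{-\delta}$, we obtain $(P_{ae^\delta})$ at time $t'$; the inequalities with $|j|=n$ do not involve $a$ and already hold. As $e^2>4$, we reach $a\ge2\ell$ within $2n^2$ rises. Take $j=0$ to conclude.
\end{proof}

As in \cite{Gas21}, we now place infinitely many such gains on intervals accumulating at time $0$.

\begin{proposition}\label{prop:cascade}
Let $u_0$ be given by \eqref{eq:datum}, let $t_k\downarrow0$ and $n_k\ge n_*$. Suppose that for each $k\ge k_0$ the interval $[t_{k+1},t_k]$ is $n_k$-active for $\xi$, and that for all smooth $\zeta$ close enough to $\xi$ (depending on $k$)
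\begin{equation}\label{eq:wall}
S(u_0,\zeta)(t,x)\ge17n_k|x|_1\qquad\text{for }t\le t_k,\ |x|_1\le2^{-k}/n_k .
\end{equation}
Then $u_0$ branches, and $\bar u(t)$ is a measurable function of $\xi|_{[0,t]}$.
\end{proposition}

\begin{proof}
Let $u^\varepsilon$ be the unique solution with the Lipschitz datum $u_0\vee\varepsilon$. By well-posedness, $u^\varepsilon(t)$ depends continuously on $\xi|_{[0,t]}$. As $\varepsilon\downarrow0$ these functions decrease to some $\bar u$, uniformly by Lemma \ref{lem:comp}. Fix smooth $\xi^n\to\xi$. If $\varepsilon_n\to0$ slowly enough, then $S(u_0\vee\varepsilon_n,\xi^n)\to\bar u$, so $\bar u$ is a solution.

Fix $\varepsilon$ and any $K\geq k_0$ with $2^{-K}\le\varepsilon$. The function $S(u_0\vee\varepsilon,\xi^n)$ is at least $2^{-K}$ everywhere, is minimal at $x=0$, and dominates $S(u_0,\xi^n)$. For large $n$ we can apply Lemma \ref{lem:lift} with $\ell=2^{-k}$, successively for $k=K,K-1,\dots,k_0$. This gives $u^\varepsilon(t_k,0)\ge2^{1-k}$ for all $k\ge k_0$, whatever $\varepsilon$ is. Since $\bar u(\cdot,0)$ is nondecreasing, it is positive on $(0,1]$.

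By \eqref{eq:zero}, any limit point of $S(u_0,\xi^n)$ vanishes at $x=0$. If $0<a<\bar u(1,0)$, the intermediate value theorem gives, for large $n$, some $\varepsilon_n'\in[0,\varepsilon_n]$ with $S(u_0\vee\varepsilon'_n,\xi^n)(1,0)=a$. Lemma \ref{lem:comp} provides a limit point.
\end{proof}

To find active intervals we use successive exit times. Starting from $\tau_0$, set
\[
\tau_{j+1}=\inf\{t>\tau_j:|\xi_t-\xi_{\tau_j}|=2n^{-2}\}.
\]
An interval containing $6n^2-1$ consecutive steps, on which $\xi$ oscillates by at most $1$, is $n$-active. Indeed, the numbers of upward and downward steps differ by at most $n^2/2$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Take $\omega(r)=r\log(1/r)^\beta$ near $0$, so that $u_0\in\C_\beta$. Let $n_k=\lfloor(k\log2)^\beta/17\rfloor$. Then $\omega(2^{-k}/n_k)\ge17\cdot2^{-k}$ for large $k$, and \eqref{eq:wall} follows from concavity and \eqref{eq:stat}.

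If $\xi$ is $\alpha$-irregular, each step takes time $O(n^{-2/\alpha})$. So for large $n$, every interval of length $Cn^{2-2/\alpha}$ is $n$-active. Since $\beta>\beta_\alpha$, the times $t_k=C\sum_{j\ge k}n_j^{2-2/\alpha}$ are finite and tend to $0$. Proposition \ref{prop:cascade} applies.
\end{proof}

When $d=1$ the walls of the well can sink, and we need to control by how much.

\begin{lemma}\label{lem:wall}
There is $C_0\ge17$ with the following property. Let $d=1$, $n\ge n_*$ and $\ell>0$. Let $\xi$ be smooth, and suppose that $[0,t]$ is split into $6n^2$ intervals, on each of which $\xi$ stays within $3n^{-2}$ of its initial value. If $u(0,x)\ge C_0\min(n|x|,\ell)$, then $u\ge17n|x|$ on $[0,t]\times[-\ell/n,\ell/n]$.
\end{lemma}

\begin{proof}
We have $u\ge0$, and by symmetry we may work on $x\ge0$. For $\Lambda,R\ge1$ and $\eta>0$ put
\[
w(p)=\eta(e^{-\Lambda p/R}-e^{-\Lambda}),\qquad\Psi_{\eta,R}(x)=\min_{0\le p\le R}(w(p)+px).
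\]
Then $\Psi_{\eta,R}\le\min(Rx,\eta)$, and $\Psi_{\eta,R}=Rx$ for $x\le\eta\Lambda e^{-\Lambda}/R$. Also $\theta\Psi_{\eta,R}=\Psi_{\theta\eta,\theta R}$ for $\theta>0$. If $|\delta|R$ is small, \eqref{eq:lambda} and \eqref{eq:wdelta} give, with $p=\mu P$,
\[
w_\delta''(P)\ge\tfrac12w''(p)-C|\delta|\big(R|w'(p)|+w(p)\big)\ge\eta\Lambda e^{-\Lambda p/R}\Big(\frac{\Lambda}{2R^2}-2C|\delta|\Big).
\]
So, while $|\delta|<\Lambda/(4CR^2)$, the minimum of the evolved lines is a classical solution. It vanishes at $x=0$ and is at least $e^{-4|\delta|}\Psi_{\eta,R}$.

Choose $R=17e^{72}n$, then an absolute constant $\Lambda$ with $3n^{-2}<\Lambda/(4CR^2)$, and then $\eta=e^{\Lambda}R\ell/n$. For large $C_0$ we have $u(0,\cdot)\ge\Psi_{\eta,R}$. Compare on each interval in turn, restarting from a multiple of $\Psi_{\eta,R}$. This only decreases the parameter $R$, which stays above $17n$. We obtain $u\ge e^{-72}\Psi_{\eta,R}$ on $[0,t]$, which implies the claim.
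\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}(2)]
Let $\tau^n_j$ be the exit times started from $0$. We claim that $\tau^n_{6n^2}\to0$. Otherwise some $[0,t]$ contains at most $6n^2$ steps for infinitely many $n$. The absolute increments of $\xi$ over any partition of $[0,t]$ into $N$ intervals then sum to at most $2n^{-2}(6n^2+2N)$. So the variation is at most $12$, a contradiction.

We can thus choose large $n_k\uparrow\infty$ inductively so that $t_k=\tau^{n_k}_{6n_k^2}$ satisfies $t_{k+1}\le\tau_1^{n_k}$. Then $[t_{k+1},t_k]$ is $n_k$-active for large $k$. Let $\omega$ be the least concave majorant of
\[
r\mapsto1\wedge\sup_kC_0\min(n_kr,2^{-k}).
\]
This is a modulus of continuity. For large $k$, \eqref{eq:wall} follows from Lemma \ref{lem:wall} if $d=1$, and from \eqref{eq:stat} if $d=2$. We conclude by Proposition \ref{prop:cascade}.

If $\xi$ is random, take at each stage the smallest possible $n_k$. Define $\omega$ using deterministic numbers $\bar n_k$ with $\mathbb P(n_k>\bar n_k)\le2^{-k}$. Almost surely $n_k\le\bar n_k$ for large $k$, and the same argument applies.
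\end{proof}

\subsection{Proof of Theorem \ref{thm:blow}}

Suppose that the solution $u$ stays bounded in $W^{1,\infty}$ on $[0,T]$. Since $0$ is a solution, $u\ge0$. The sets
\[
K_t=\{p:\ u(t,x)\ge p\cdot x\text{ for all $x$ near }0\}
\]
are convex and uniformly bounded, and $K_0$ is the closed disc $B_{R_0}$. Near the origin, $p\cdot x$ is a solution if $p$ follows the flow $\Theta$ of the radial vector field
\[
b(p)=g(p)p\ \text{ in case (a)},\qquad b(p)=g(p)p/\sqrt{1+|p|^2}\ \text{ in case (b)},
\]
evaluated at the increment of the signal.

\emph{Step 1: $\Theta_{\xi_t-\xi_s}(K_s)\subset K_t$ for $s\le t\le T$.} Let $p\in K_s$, and let $\chi\in C^\infty_c$ take values in $[0,1]$ and equal $1$ near $0$. For small $r$ we have $(p\cdot x)\chi(x/r)\le u(s,x)$. By comparison for the approximations, $u$ stays above the classical solution issued from this function. That solution equals $\Theta_{\xi_t-\xi_s}(p)\cdot x$ near $0$, because the characteristic from $0$ does not move.

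The equation is invariant under $u\mapsto r^{-1}u(t,rx)$, in case (b) for functions supported near the origin. So the classical solution exists for a range of increments which is independent of small $r$ and locally uniform in $p$. Finitely many such steps prove the claim.

\emph{Step 2: growth of the disc.} On every half-line, $p_1+\pi\sin p_2$ covers an interval of length at least $2\pi$. By periodicity and compactness, there is $C_1$ such that every segment of length $C_1$ meets both $\{g>1/2\}$ and $\{g<-1/2\}$. Let $\delta(R)=\Lambda R^{-2}$ in case (a) and $\delta(R)=\Lambda R^{-1}$ in case (b), where $\Lambda=2C_1^2+12$.

Suppose that $B_R\subset K_s$ with $R$ large, and that $\xi_t-\xi_s=\pm\delta(R)$. Fix a unit vector $e$. Projecting a tangent segment onto the circle, we find $p$ with $|p|=R$, $|p-Re|\le C_1$ and $\pm g(p)\ge2/5$. The flow moves $p$ by $O(1/R)$, so $\pm g\ge1/3$ along the way. Thus $p$ moves radially outwards by at least $\Lambda/(4R)$, and
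\[
e\cdot\Theta_{\pm\delta(R)}(p)\ge\Big(R+\frac\Lambda{4R}\Big)\Big(1-\frac{C_1^2}{2R^2}\Big)\ge R+\frac2R .
\]
Since $e$ is arbitrary and $K_t$ is convex, $B_{R+1/R}\subset K_t$.

\emph{Step 3.} Let $R_{k+1}=R_k+1/R_k$, so that $R_k^2\ge R_0^2+2k$. By irregularity, the passage from $R_k$ to $R_{k+1}$ takes time at most $C\delta(R_k)^{1/\alpha}$. In both cases the sum of these times is finite, and it is less than $T$ for large $R_0$. This contradicts the uniform bound on $K_t$. \qed

\section{Lipschitz solutions}

Following Lions and Souganidis \cite{LS98a,Sou19}, we double the variables and use classical solutions of the doubled equation as test functions. What has to be arranged is that their lifetime does not shrink with the penalization scale.

We need the following facts on rough flows of $C_b^\infty$ vector fields \cite[Chapters 10--11]{FV}. The displacement (flow minus identity) between times $s$ and $t$ depends continuously on the signal in $C_b^2$, uniformly in $s,t$. Its $C^2_b$ norm is at most $C\|\xi\|_{q\text{-var};[s,t]}$ when the latter norm is at most $1$. For $m=1$ the flow is a smooth function of $\xi_t-\xi_s$, so continuity in the signal and smallness on short intervals hold for all continuous signals.

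\subsection{Proof of Theorem \ref{thm:lip}(1)}

\begin{lemma}\label{lem:local}
Given $H$, $\xi$ and $L\ge1$, there is $\tau>0$ with the following property. Let $\zeta,\zeta'$ be smooth and close enough to $\xi$. Let $u,v$ be viscosity solutions driven by $\zeta,\zeta'$, whose values at time $s$ are bounded by $L$ and $L$-Lipschitz. Then on $[s,(s+\tau)\wedge1]$ they are bounded by $L+1$ and $16L$-Lipschitz, and
\[
\|u(t)-v(t)\|_\infty\le2\|u(s)-v(s)\|_\infty+o(1),
\]
where $o(1)\to0$ as $\zeta,\zeta'\to\xi$, uniformly in $s,t$ and the data.
\end{lemma}

\begin{proof}
\emph{Step 1: passing to graphs.} Multiply $H$ by a compactly supported cutoff in $(p,u)$, equal to $1$ on $\{|p|\le17L,\ |u|\le L+2\}$. It suffices to prove the lemma for the truncated equation, since the stated bounds then show that the cutoff is inactive. For $X=(x,z)$ and $P=(p,p')$ in $\R^d\times\R$ define
\[
\cH(P,X)=-p'H(-p/p',z,x)\ \text{ if }p'<0,\qquad\cH(P,X)=0\ \text{ if }p'\ge0 .
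\]
This is positively $1$-homogeneous in $P$ and, thanks to the cutoff, smooth for $P\ne0$.

As usual in the level set method \cite{Gig06}, $1_{\{z\le u(t,x)\}}$ is a subsolution of $U_t=\cH(DU,X)\cdot\dot\zeta$. Indeed, $u-z$ solves this equation with $(x,u(t,x))$ in place of $X$, and by homogeneity so does any continuous nondecreasing function of $u-z$. Choose one which rises from $0$ to $1$ on $[-1/k,0]$. Replacing $(x,u)$ by $X$ then makes an error $O(|DU|/k)$, and we let $k\to\infty$. Likewise $1_{\{z<v(t,x)\}}$ is a supersolution for $\zeta'$. With $Y=(y,z')$, the function $W=1_{\{z\le u(t,x)\}}-1_{\{z'<v(t,y)\}}$ is therefore a subsolution of
\begin{equation}\label{eq:double}
W_t=\cH(D_XW,X)\cdot\dot\zeta-\cH(-D_YW,Y)\cdot\dot\zeta' .
\end{equation}

By homogeneity, the characteristics $\dot X=-\cH_P\cdot\dot\zeta$, $\dot P=\cH_X\cdot\dot\zeta$ induce a flow of $C_b^\infty$ vector fields on $\R^{d+1}\times\mathbb S^d$. Let $X+E_t(X,\nu)$ be the position at time $t$ when starting from $(X,\nu)$ at time $s$. Define $E'_t$ similarly for $\zeta'$. Given $\kappa>0$, we can choose $\tau$ so that $E_t,E'_t$ have $C^2$ norm at most $\kappa$ for $t-s\le\tau$ and $\zeta,\zeta'$ near $\xi$. Moreover $\Delta=\sup_{s,t}\|E_t-E'_t\|_{C^1}=o(1)$. For small $\kappa$, the classical solutions issued from the constants $\pm L$ exist and give the bound $L+1$.

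\emph{Step 2: the test function.} Let $e$ be the last basis vector of $\R^{d+1}$. For $0<\varepsilon\le1$ with $\Delta\le\kappa\varepsilon$, use coordinates $(Y,Z)$ defined by
\[
X=Y+\varepsilon(8Le+Z).
\]
With $\nu=Z/|Z|$, the characteristics of \eqref{eq:double} for the datum $|Z|$ displace $(Y,Z)$ by
\[
\Big(E_t'(Y,\nu),\ \ \frac{E_t(X,\nu)-E_t(Y,\nu)}\varepsilon+\frac{(E_t-E_t')(Y,\nu)}\varepsilon\Big).
\]
The first quotient equals $\int_0^1D_XE_t\big(Y+\theta\varepsilon(8Le+Z),\nu\big)(8Le+Z)\,d\theta$. So on $\{\frac14\le|Z|\le3\}$ the displacement has $C^1$ norm at most $C_L\kappa$, \emph{whatever the value of $\varepsilon$}.

Multiply the displacement by a cutoff supported in this shell and equal to $1$ on $\{\frac12\le|Z|\le\frac52\}$. For $\kappa$ small, depending only on $L$ and $d$, we obtain diffeomorphisms $\Gamma_t$ of the $(Y,Z)$-space which move points by at most $\frac14$. Let $f$ be smooth and nondecreasing, with $f=0$ on $[0,1]$ and $f=1$ on $[2,\infty)$. By the method of characteristics and homogeneity, $\varphi=f(|Z|)\circ\Gamma_t^{-1}$ is a classical solution of \eqref{eq:double}. It vanishes where $|Z|\le\frac12$.

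\emph{Step 3: comparison.} Suppose that $u(s)\le v(s)+4L\varepsilon$. If $W(s,X,Y)=1$, then $z-z'\le4L\varepsilon+L|x-y|$. This excludes $|Z|<2$, which would give $z-z'>6L\varepsilon$ and $|x-y|<2\varepsilon$. So $W\le\varphi$ at time $s$, hence up to time $s+\tau$. Taking $z'=v(t,y)$ and $z=z'+8L\varepsilon$, we find
\[
u(t,x)<v(t,y)+8L\varepsilon\qquad\text{whenever }|x-y|\le\varepsilon/2 .
\]
For $u=v$ and $\zeta=\zeta'$ every $\varepsilon\in(0,1]$ is allowed, which gives the Lipschitz constant $16L$. In general take $x=y$ and let $\varepsilon$ decrease to $\|u(s)-v(s)\|_\infty/(4L)+\Delta/\kappa$, which is less than $1$ for $\zeta,\zeta'$ near $\xi$. Then exchange $u$ and $v$.
\end{proof}

Let $\|u_0\|_{W^{1,\infty}}\le L-1$. By the lemma, $S(u_0,\xi^n)$ is Cauchy on $[0,\tau]$. If $u_0^n\to u_0$ and $0<\eta<1$, then $S(u_0^n,\xi^n)$ eventually lies between the two solutions $S(u_0\pm\eta,\xi^n)$. These are within $2\eta+o(1)$ of $S(u_0,\xi^n)$, so the problem is well posed on $[0,\tau]$.

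The same argument extends well-posedness from $[0,s]$ to $[0,(s+\tau)\wedge1]$ whenever $\|u(s)\|_{W^{1,\infty}}\le L-1$. Since $\tau$ does not depend on $s$, the blow-up alternative follows. \qed

\subsection{Proof of Theorem \ref{thm:lip}(2)}

The characteristic vector fields $(-H^i_p,H^i_x)$ now belong to $C_b^\infty(\R^{2d})$. Consider a smooth signal and a time interval on which their flow, started at the left endpoint, has displacement at most $\delta$ in $C^2$. We claim that if $R\ge1$ and $\delta\le c/R$, for a small constant $c\le1$, then an $R$-Lipschitz solution stays $(R+\delta)$-Lipschitz on this interval.

Put $z=x-y$ and $\rho=\sqrt{\varepsilon^2+|z|^2}$. We solve
\[
\varphi_t=\big(H(D_x\varphi,x)-H(-D_y\varphi,y)\big)\cdot\dot\xi
\]
from the datum $R\rho$. The initial momentum $p=Rz/\rho$ satisfies $|D_zp|\le R/\rho$. If $E$ is the spatial displacement, the characteristic map is
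\[
(y,z)\mapsto\big(y+E(y,p),\ z+E(y+z,p)-E(y,p)\big),
\]
with Jacobian
\[
\begin{pmatrix}I+O(\delta)&O(\delta R/\rho)\\ O(\delta\rho)&I+O(\delta R)\end{pmatrix}.
\]
Conjugation by $\mathrm{diag}(I,\rho I)$ turns this matrix into $I+O(\delta R)$, so it is invertible. The map is a proper local diffeomorphism of $\R^{2d}$, hence a diffeomorphism, and $\varphi$ is classical. It satisfies $|D_x\varphi|\le R+\delta$. On the diagonal the two characteristics coincide, so $\varphi=R\varepsilon$ there. Comparison gives
\[
u(t,x)-u(t,y)\le\varphi\le R\varepsilon+(R+\delta)|x-y|,
\]
and the claim follows as $\varepsilon\to0$.

Start from a Lipschitz constant $R_0\geq 1$ and set $R_{k+1}=R_k+1/R_k$, so that $R_k^2\le R_0^2+3k$. By \eqref{eq:levy}, the claim applies at the $k$-th step on an interval of length $c'/((k+2)\log(k+2))$, for all smooth signals close enough to $\xi$. These lengths have infinite sum, so finitely many steps cover $[0,1]$. Hence the gradient stays bounded.

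Since $H$ does not depend on $u$, the map $S(\cdot,\xi^n)$ is nonexpansive in the supremum norm. On each interval of a fixed short length, comparison with the classical solution issued from $0$ shows that $\|u\|_\infty$ grows by at most $1$. So there is no blow-up. Well-posedness extends to $BUC$ by nonexpansiveness and density. \qed

\end{document}
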